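\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Dmin}{\Delta^{\min}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\cost}{cost}

\title{A nearly optimal Hajnal--Szemer\'edi theorem for oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f(k)$ be the largest $d$ for which every oriented graph whose vertices all have indegree or outdegree at most $d$ has an equitable acyclic $k$-coloring. Chang, DeBiasio, Kierstead, Wei and Yan showed that $k-1\le f(k)\le(1+o(1))k\log_2k$ and asked for the value of $f(k)$. We prove that
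\[
 f(k)=\Omega\Bigl(\frac{k\log k}{\log\log k}\Bigr),
\]
which determines $f(k)$ up to a factor of order $\log\log k$.

In particular, such oriented graphs have dichromatic number $O(d\log\log d/\log d)$. This proves a conjecture of Kawarabayashi and Picasarri-Arrieta in a strong form. It also gives the bound conjectured by Erd\H{o}s and Neumann-Lara, up to a factor $\log\log d$, with equitable color classes and with only one of the two degrees bounded at each vertex.
\end{abstract}

\noindent\textbf{Keywords:} Oriented graphs; equitable coloring; dichromatic number; transitive tournaments.

\noindent\textbf{Mathematics Subject Classifications:} 05C15; 05C20; 05C35; 05C70.

\section{Introduction}

All digraphs are finite and have no loops or parallel arcs. An \emph{oriented graph} is a digraph with no directed cycle of length two. A set of vertices is \emph{acyclic} if it contains no directed cycle, and an \emph{acyclic $k$-coloring} is a partition of the vertex set into $k$ possibly empty acyclic sets. The coloring is \emph{equitable} if the sizes of these sets differ by at most one. The \emph{dichromatic number} $\vec\chi(D)$ is the least $k$ for which $D$ has an acyclic $k$-coloring. We write
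\[
 \Dmin(D):=\max_{v\in V(D)}\min\{d^+(v),d^-(v)\}.
\]

Hajnal and Szemer\'edi~\cite{HS} proved that graphs of maximum degree less than $k$ have equitable proper $k$-colorings. Directed versions were obtained by Czygrinow, DeBiasio, Kierstead and Molla~\cite{CDKM} and by Treglown~\cite{Treglown}. The following one, conjectured by Treglown, was recently deduced from the undirected theorem.

\begin{theorem}[Chang, DeBiasio, Kierstead, Wei and Yan~\cite{CDKWY}]\label{thm:cdkwy}
Every digraph $D$ with $\Dmin(D)\le k-1$ has an equitable acyclic $k$-coloring.
\end{theorem}

The complete digraph on $k+1$ vertices shows that this is sharp, but it is not an oriented graph. For $k\ge2$, let $f(k)$ be the largest integer $d$ such that all oriented graphs with $\Dmin\le d$ have equitable acyclic $k$-colorings.

\begin{question}[\cite{CDKWY}]\label{q:f}
How large is $f(k)$?
\end{question}

Theorem~\ref{thm:cdkwy} gives $f(k)\ge k-1$. For even $k$, this improves to $f(k)\ge k$ by a conditional result of~\cite{CDKWY} and the recent proof of the Chen--Lih--Wu conjecture by Choi and Sieniawski~\cite{CS}. In the other direction, the random tournaments of Erd\H{o}s and Moser~\cite{EM} give $f(k)\le(1+o(1))k\log_2k$; see \cite[Observation~3.2]{CDKWY}.

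This gap is present even if the sizes of the color classes are ignored. Erd\H{o}s and Neumann-Lara~\cite{Erdos} conjectured that oriented graphs of maximum total degree $d$ have dichromatic number $O(d/\log d)$. The published bounds for general oriented graphs that we know of, including those of Harutyunyan and Mohar~\cite{HM}, Golowich~\cite{Golowich}, and Kawarabayashi and Picasarri-Arrieta~\cite{KPA}, are linear in $d$. For $\Dmin$, Picasarri-Arrieta~\cite{PA} proved $\vec\chi(D)\le\max\{2,\Dmin(D)\}$, and Harutyunyan, Kawarabayashi, Picasarri-Arrieta and Puig i Surroca~\cite{HKPP} saved one more color when $\Dmin(D)$ is large. A saving by a constant factor was conjectured in~\cite{KPA}.

\begin{conjecture}[Kawarabayashi and Picasarri-Arrieta~\cite{KPA}]\label{con:kpa}
There is $\varepsilon>0$ such that $\vec\chi(D)\le\ceil{(1-\varepsilon)(\Dmin(D)+1)+2\varepsilon}$ for every oriented graph $D$.
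\end{conjecture}

Our main result shows that the upper bound on $f(k)$ is close to the truth.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every $k\ge3$, every oriented graph $D$ with
\[
 \Dmin(D)\le c\,\frac{k\log k}{\log\log k}
\]
has an equitable acyclic $k$-coloring. Consequently $f(k)=k(\log k)^{1-o(1)}$.
\end{theorem}

There is no restriction on the order of $D$, and its maximum degree may be arbitrarily large. In the complementary language, every semicomplete digraph on $n=kr$ vertices in which each vertex has indegree or outdegree at least $n-1-ck\log k/\log\log k$ can be partitioned into $k$ transitive tournaments of order $r$.

We first prove the theorem without the condition on the class sizes.

\begin{theorem}\label{thm:dichromatic}
There is a constant $C$ such that, for all sufficiently large $d$, every oriented graph $D$ with $\Dmin(D)\le d$ satisfies $\vec\chi(D)\le Cd\log\log d/\log d$.
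\end{theorem}

Conjecture~\ref{con:kpa} follows. Indeed, when $\Dmin(D)$ is at least some constant $d_0$, Theorem~\ref{thm:dichromatic} gives $\vec\chi(D)\le\Dmin(D)/2$. Otherwise, for $\varepsilon\le1/d_0$ the conjectured bound is at least $\Dmin(D)+1$, and Theorem~\ref{thm:cdkwy} applies. We have not removed the factor $\log\log$ from either theorem, so the exact order of $f(k)$ is not determined here.

The proof has three steps. In Section~\ref{sec:sets} we find acyclic sets of size $\Omega(n\log d/d)$, which is the order of magnitude conjectured by Aharoni, Berger and Kfir~\cite{ABK}. We start with a model in which arcs are merely penalized, and gradually forbid the backward ones. The key inequality is a second-order optimality condition in the spirit of Motzkin and Straus~\cite{MS}. In Section~\ref{sec:coloring} we pass from large acyclic sets to colorings by repeatedly reducing the norm of a weighted adjacency matrix. This uses a Cheeger-type argument and a consequence, due to Akemann and Weaver~\cite{AW}, of the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava~\cite{MSS}. In Section~\ref{sec:equitable} we balance the classes by an absorbing argument. The closest undirected results are the $O(\Delta/\log\Delta)$ coloring bounds for graphs with a forbidden clique, due to Johansson~\cite{Johansson} for triangles and to OpenAI~\cite{OpenAI} in general. We do not use them, and our underlying graphs may contain arbitrarily large cliques.

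\subsection{Notation}

Logarithms are natural unless a base is shown, and $d$ is always sufficiently large. We write $uv$ for the arc from $u$ to $v$. Vectors have the Euclidean norm and matrices the operator norm. Inequalities between vectors are entrywise, and $W_U$ is the principal submatrix of $W$ on $U$. If $W$ is symmetric with nonnegative entries, then $\|W\|$ is its largest eigenvalue, and $W\psi\le\lambda\psi$ for a positive vector $\psi$ implies $\|W\|\le\lambda$.

A \emph{level function} on an oriented graph $D$ is a map $\ell:V(D)\to\mathbb Z$, and its nonempty fibers are the \emph{levels}. An arc $uv$ is \emph{active} if $\ell(u)\ge\ell(v)$. A set is \emph{good} if it is acyclic and contains no arc $uv$ with $\ell(u)>\ell(v)$. Subsets of good sets are good, and so is the union of two disjoint good sets with no active arc between them. For $S\subseteq V(D)$, put
\[
 \cost(S):=\sum_{uv}\bigl(1+\ell(u)-\ell(v)\bigr),
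\]
where the sum is over the active arcs of $D[S]$.

\section{Large acyclic sets}\label{sec:sets}

To control class sizes later, we need a good set that is large in each of two given parts.

\begin{proposition}\label{prop:sets}
Let $D$ be an oriented graph with a level function, and let $V(D)=V_1\cup V_2$ be a partition with $|V_1|=|V_2|=n\ge200d$. Suppose that every level lies in $V_1$ or in $V_2$ and has at least $n/\sqrt d$ vertices, and that $\cost(V(D))\le dn$. Then some good set has at least $\frac{n\log d}{20000d}$ vertices in each of $V_1$ and $V_2$.
\end{proposition}

\subsection{A soft model}

Fix $D$ as in the proposition and set $h:=\frac1{20}\log d$. A \emph{model} consists of a finite linearly ordered set of \emph{types}, a level $L_\tau$ for each type $\tau$, and parameters
\[
 a\in(0,1],\qquad \beta\in(0,\tfrac12],\qquad b_{\sigma\tau}=b_{\tau\sigma}\in[0,\tfrac12]\quad(\sigma\ne\tau).
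\]
A \emph{particle} is a pair $(\tau,v)$ with $v\in L_\tau$. Consider particles $z=(\sigma,u)$ and $z'=(\tau,v)$ with $\sigma\le\tau$, possibly equal. They form an \emph{inner pair} if $\sigma=\tau$ and $u,v$ are adjacent, and a \emph{backward pair} if $\sigma<\tau$ and $vu$ is an arc. Let $\kappa(z,z')=\kappa(z',z)$ be the product of those of the following factors that apply:
\begin{itemize}[itemsep=0pt]
\item $e^{-\beta}$, if $u$ and $v$ lie in the same part $V_i$;
\item $a$, if the pair is inner;
\item $b_{\sigma\tau}$, if the pair is backward.
\end{itemize}
The \emph{weight} of a list $z_1,\dots,z_N$ of particles, with repetitions allowed, is $e^{hN}\prod_{i<j}\kappa(z_i,z_j)$.

Given $y=(y_\tau)\ge0$, form a random list by taking each particle $(\tau,v)$ independently a Poisson number of times with mean $y_\tau$. Let $\Phi(y)$ be the logarithm of its expected weight. The \emph{value} of the model is $\max_y\Phi(y)$. Because of the factors $e^{-\beta}$, the weight is bounded and tends to zero as $N\to\infty$. Hence the maximum is attained in a compact set that depends only on the types and on a lower bound for $\beta$. In particular, the value is continuous in the parameters.

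The first lemma says that backward pairs can be forbidden at a small price in $a$ and $\beta$.

\begin{lemma}\label{lem:harden}
Suppose that $\sum_{\tau\ne\sigma}b_{\sigma\tau}\le\varepsilon$ for all $\sigma$, and that $a+4\varepsilon\le1$. Replacing $(a,\beta,b)$ by $(a+4\varepsilon,\beta e^{-4\varepsilon},0)$ does not decrease the value.
\end{lemma}

\begin{proof}
For $t\in[0,1]$, use the parameters $a+4\varepsilon t$, $\beta_t:=\beta e^{-4\varepsilon t}$ and $(1-t)b$. Fix $t<1$ and a maximizer $y$ of $\Phi$ for these parameters. We show that $\partial_t\Phi(y)\ge0$. The value is then a continuous function of $t$ whose lower right derivative is everywhere nonnegative, so it is nondecreasing.

Write $y_z=y_\tau$ for a particle $z$ of type $\tau$. Then $\Phi(y)=\log Z(y)-\sum_\tau y_\tau|L_\tau|$, where
\[
 Z(y)=\sum_{N\ge0}\frac1{N!}\sum_{z_1,\dots,z_N}\ \prod_i e^hy_{z_i}\prod_{i<j}\kappa(z_i,z_j).
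\]
Let $\E$ denote expectation for the distribution on lists proportional to the terms of this sum. Put
\[
 r(z):=e^hy_z\prod_i\kappa(z,z_i),\qquad R_\sigma:=\sum_{z\in\sigma}r(z),\qquad \mu(z,z'):=\E[r(z)r(z')],
\]
where $z\in\sigma$ means that $z$ has type $\sigma$. Differentiating the series gives
\begin{align}
 y_\sigma y_\tau\,\partial_\sigma\partial_\tau\Phi
 &=\sum_{z\in\sigma,\,z'\in\tau}\mu(z,z')\kappa(z,z')-\E R_\sigma\,\E R_\tau,\label{eq:hess}\\
 \partial_t\Phi&=\frac12\sum_{z,z'}\mu(z,z')\,\partial_t\kappa(z,z').\label{eq:dt}
\end{align}
The matrix on the left of \eqref{eq:hess} is negative semidefinite, since $y$ is a maximizer and the rows with $y_\sigma=0$ vanish. Therefore the matrix
\[
 M_{\sigma\tau}:=\sum_{z\in\sigma,\,z'\in\tau}\mu(z,z')\bigl(1-\kappa(z,z')\bigr)
 =\operatorname{Cov}(R_\sigma,R_\tau)-y_\sigma y_\tau\,\partial_\sigma\partial_\tau\Phi
\]
is positive semidefinite. For $\sigma<\tau$, let $B_{\sigma\tau}$ be the sum of $\mu(z,z')$ over backward pairs with $z\in\sigma$ and $z'\in\tau$. We have $\kappa\le1$ on all pairs and $\kappa\le\frac12$ on backward pairs, so
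\[
 B_{\sigma\tau}\le2M_{\sigma\tau}\le M_{\sigma\sigma}+M_{\tau\tau}.
\]
On a backward pair, $\partial_t\kappa\ge-b_{\sigma\tau}$. Thus the backward pairs contribute at least
\[
 -\sum_{\sigma<\tau}b_{\sigma\tau}B_{\sigma\tau}\ge-\varepsilon\sum_\sigma M_{\sigma\sigma}
\]
to \eqref{eq:dt}. On all other pairs, $\partial_t\kappa\ge0$. Moreover, $e^{-\beta_t}\ge\frac12$, so $\partial_t\kappa\ge2\varepsilon$ on inner pairs, and $\partial_t\kappa\ge2\varepsilon\beta_t$ on the remaining pairs of equal type. In both cases $\partial_t\kappa\ge2\varepsilon(1-\kappa)$. Hence pairs of equal type contribute at least $\varepsilon\sum_\sigma M_{\sigma\sigma}$ to \eqref{eq:dt}, as required.
\end{proof}

The second lemma is where we use that $D$ is oriented.

\begin{lemma}\label{lem:split}
Given a model with $b=0$ and $a\le10^{-3}$, there is a model of at least the same value with $b=0$, in which $a$ and $\beta$ are replaced by $5a^{4/3}\le a/2$ and $\beta\exp(-4a^{4/3})\ge\beta e^{-2a/5}$.
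\end{lemma}

\begin{proof}
Replace each type $\tau$ by two consecutive types $\tau^0<\tau^1$ with the same level. Replace $a$ by $a':=a^{4/3}$, set $b_{\tau^0\tau^1}:=a'$, and let all other entries of $b$ be zero. Taking $y_{\tau^0}=y_{\tau^1}=y_\tau/2$ amounts to giving independent uniform bits to the members of the old random list.

A pair that was inner loses its factor $a$. It receives the factor $a'$ instead, unless the tail of its unique arc has bit $0$ and the head has bit $1$. So it receives $a'$ with probability $\frac34$. No other factor changes. Since $(a')^{3/4}=a$, Jensen's inequality shows that the expected new weight, given the old list, is at least the old weight. Now apply Lemma~\ref{lem:harden} with $\varepsilon=a'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sets}}

Set $p:=\frac{\log d}{2000d}$, $m:=pn$ and $\beta_0:=h/m=100d/n\le\frac12$. Note that $hm\to\infty$ as $d\to\infty$.

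Start with one type for each level, in increasing order. Let $a=10^{-4}$ and $\beta=\beta_0$, and let $b_{\sigma\tau}=a^{1+j}$ when the values of $\ell$ on $L_\sigma$ and $L_\tau$ differ by $j$. Taking $y_\tau=p$ for all $\tau$ and using Jensen's inequality, we see that the value is at least
\begin{equation}\label{eq:lower}
 2hm-\beta_0m^2-p^2\cost(V(D))\log10^4\ge hm-10pdm=0.9hm.
\end{equation}
Apply Lemma~\ref{lem:harden} with $\varepsilon=10^{-4}$, and then apply Lemma~\ref{lem:split} repeatedly. We reach a model of value at least $0.9hm$ with
\[
 b=0,\qquad a\le e^{-2hm},\qquad \beta\ge\beta_0e^{-8\cdot10^{-4}}\ge0.99\beta_0.
\]

Suppose that no good set has at least $m/10$ vertices in each part. Take any $y$, and let $N_i$ count the members of the random list whose vertex lies in $V_i$. The weight is at most $e^{\phi(N_1)+\phi(N_2)}$, where
\[
 \phi(N):=hN-0.99\beta_0\binom N2\le\min\{hN,\,0.51hm\}.
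\]
A list with a backward pair has weight zero, and one with an inner pair has weight at most $ae^{1.02hm}\le1$. In any other list, every arc between the vertices used goes from an earlier type to a later type. These vertices therefore form a good set, so for some $i$ fewer than $m/10$ of them lie in $V_i$. If $N_i\le m/5$, the weight is at most $e^{0.71hm}$.

It remains to bound the probability that $N_i>m/5$ while fewer than $m/10$ distinct vertices of $V_i$ are used. Given $N_i=N$, the $N$ vertices can be sampled independently from a distribution that is uniform within each level. Each vertex has probability at most $\sqrt d/n$. At least $N/2$ of the samples must repeat an earlier vertex at a time when fewer than $m/10$ vertices have appeared. This has probability at most
\[
 2^N\bigl(m\sqrt d/n\bigr)^{N/2}\le d^{-N/10}\le e^{-0.4hm}.
\]
The expected weight is thus at most $1+e^{0.71hm}+2e^{0.62hm}<e^{0.9hm}$ for every $y$, which is a contradiction.\qed

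\begin{corollary}\label{cor:one}
Let $\lambda\ge\sqrt d$. If $S$ meets at most $\log d$ levels of an oriented graph and $\cost(S)\le\lambda|S|$, then $S$ contains a good set of size at least $10^{-6}|S|\log d/\lambda$.
\end{corollary}

\begin{proof}
Delete the levels that have fewer than $|S|/(2\log d)$ vertices in $S$. The remaining set $S_0$ has $|S_0|\ge|S|/2$. Let $V_1$ consist of $\ceil{800\lambda}$ disjoint copies of $D[S_0]$, all with the original level function. Let $V_2$ be a copy of $V_1$ whose levels are shifted so as to be different from those of $V_1$. Proposition~\ref{prop:sets} applies with $4\lambda$ in place of $d$. Some copy of $S_0$ then contains a good set of size at least $|S_0|\log(4\lambda)/(80000\lambda)$, which suffices.
\end{proof}

\section{Acyclic colorings}\label{sec:coloring}

\subsection{A symmetric matrix}

Let $\Dmin(D)\le d$. We use one palette for the vertices of outdegree at most $d$ and another for the rest, which have indegree at most $d$. Reversing arcs preserves acyclic sets, so in proving Theorem~\ref{thm:dichromatic} we may assume that every outdegree is at most $d$.

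Let $\pi(v)$ be the sum of $(2d)^{-j}$ over all $j\ge0$ and all directed walks of length $j$ ending at $v$. There are at most $|V(D)|d^j$ walks of length $j$, so the sum converges. It satisfies
\begin{equation}\label{eq:pi}
 \sum_{u\in N^-(v)}\pi(u)\le2d\,\pi(v).
\end{equation}
In particular, the integer $\floor{10\log\pi(v)/\log d}$ decreases by at most $11$ along an arc. If this integer has the same residue modulo $12$ at all vertices of a directed cycle, then it is constant on that cycle. Using $12$ palettes, it therefore suffices to color each set on which it is constant. Since \eqref{eq:pi} passes to induced subdigraphs, we may assume that $\pi(u)\le d^{1/10}\pi(v)$ for all $u,v$.

Put $s(v):=\sqrt{\pi(v)}$ and $\ell(v):=\floor{\log_2s(v)}$. There are at most $\log d$ levels. Define a symmetric matrix $W$ by $W_{uv}=W_{vu}:=s(u)/s(v)$ for each arc $uv$, with all other entries zero. The outdegree bound and \eqref{eq:pi} give $Ws\le3d\,s$ and
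\begin{equation}\label{eq:W}
 \|W\|\le3d,\qquad \sum_vW_{uv}^2\le d\cdot d^{1/10}+2d\le3d^{1.1}\quad\text{for all }u.
\end{equation}
If $uv$ is active, then $2W_{uv}\ge2^{\ell(u)-\ell(v)}\ge1+\ell(u)-\ell(v)\ge1$. Hence
\begin{equation}\label{eq:cost}
 \cost(S)\le\sum_{u,v\in S}W_{uv}\le\|W_S\|\,|S|\qquad\text{for all }S\subseteq V(D).
\end{equation}

\begin{lemma}\label{lem:weighted}
Let $\lambda\ge\sqrt d$, and let $\psi$ be a positive vector on $X\subseteq V(D)$ with $W_X\psi\le\lambda\psi$. Write $w(S):=\sum_{v\in S}\psi_v^2$ and $K:=\ceil{10^8\lambda\log\log d/\log d}$. Every $Y\subseteq X$ contains $K$ disjoint, possibly empty, good sets of total weight at least $\frac34w(Y)$.
\end{lemma}

\begin{proof}
Let $q:=10^{-6}\log d/\lambda$ and $P:=\ceil{\log_2\log d}+1$. Put $Y_j:=\{v\in Y:2^j\le\psi_v<2^{j+1}\}$. Choose a residue modulo $P$ for which the corresponding sets $Y_j$ have total weight at least $w(Y)/P$, and process these sets in decreasing order of $j$.

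From $Y_j$, first discard the vertices joined by an active arc to a vertex already selected. By \eqref{eq:cost} and Corollary~\ref{cor:one}, we can select a good set containing a proportion $q$ of the remaining vertices of $Y_j$, and so a proportion $q/4$ of their weight. The union $I$ of the selected sets is good.

If $v$ is discarded because of $u$, then $\psi_v\le\psi_u/\log d$ and $W_{uv}\ge\frac12$. The total weight discarded because of $u$ is therefore at most
\[
 \frac{2\psi_u}{\log d}\sum_{v\in X}W_{uv}\psi_v\le\frac{2\lambda\psi_u^2}{\log d}.
\]
It follows that
\[
 w(I)\ge\frac q4\Bigl(\frac{w(Y)}P-\frac{2\lambda w(I)}{\log d}\Bigr),
\]
and so $w(I)\ge qw(Y)/(8P)$. Remove $I$ and repeat. Since $K\ge16P/q$, the weight left after $K$ steps is at most $e^{-2}w(Y)$.
\end{proof}

\subsection{Reducing the norm}

Lemma~\ref{lem:weighted} controls only the total weight of the uncolored vertices, and they could still contain a dense subdigraph. To overcome this, we color a sparse sample that represents the whole matrix. The sample comes from the following theorem.

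\begin{theorem}[Akemann and Weaver~{\cite[Theorem~2.4]{AW}}]\label{thm:aw}
There is a constant $C_1$ with the following property. Let $x_1,\dots,x_m$ be vectors in a finite-dimensional Hilbert space with $\|\sum_ix_ix_i^*\|\le1$ and $\|x_i\|^2\le\delta$ for all $i$. For every $\eta\in[0,1]$ there is $X\subseteq\{1,\dots,m\}$ such that
\[
 \Bigl\|\sum_{i\in X}x_ix_i^*-\eta\sum_{i=1}^mx_ix_i^*\Bigr\|\le C_1\delta^{1/8}.
\]
\end{theorem}

Set $\eta:=d^{-1/100}$.

\begin{lemma}\label{lem:round}
Let $U\subseteq V(D)$ and $\lambda\ge d/\log d$ satisfy $\|W_U\|\le\lambda$. Then $U$ contains a union $Z$ of at most $3\cdot10^8\eta\lambda\log\log d/\log d$ good sets such that $\|W_{U\setminus Z}\|\le(1-\eta/10)\lambda$.
\end{lemma}

\begin{proof}
Let $A:=W_U/\lambda$, so $\|A\|\le1$. By \eqref{eq:W}, the columns of $A$ have squared norm at most $d^{-0.8}$. Applying Theorem~\ref{thm:aw} to these columns gives $X\subseteq U$ whose coordinate projection $Q$ satisfies
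\begin{equation}\label{eq:sample}
 \|AQA-\eta A^2\|\le C_1d^{-0.1}\le\eta^4.
\end{equation}
Let $B:=QAQ$, regarded as a matrix on $X$. Since $\|QA^2Q\|=\|AQA\|\le\eta+\eta^4$, we have
\[
 \|B\|^2=\|Q(AQA)Q\|\le\eta\|QA^2Q\|+\eta^4\le\eta^2+2\eta^4.
\]
Thus $\|B\|<\theta:=\eta+2\eta^3$. The vector $\psi:=\sum_{j\ge0}(B/\theta)^j\mathbf 1$ is positive on $X$ and satisfies $B\psi\le\theta\psi$. So Lemma~\ref{lem:weighted} applies with $\theta\lambda$ in place of $\lambda$. Let $w$ and $K$ be as in that lemma. Choose $K$ disjoint good subsets $I_1,\dots,I_K$ of $X$ whose union $Z$ has maximum weight. We show that $Z$ has the required property.

First we claim that every $Y\subseteq X$ satisfies
\begin{equation}\label{eq:setbound}
 w(Y\cap Z)\ge\frac34w(Y)-\frac{2\lambda}K\sum_{u\in Y,\,v\in X\setminus Y}B_{uv}\psi_u\psi_v.
\end{equation}
Take the $K$ good subsets of $Y$ given by Lemma~\ref{lem:weighted}, label them $J_1,\dots,J_K$ in a uniformly random order, and form the sets $(I_i\setminus Y)\cup J_i$. Whenever an active arc between $Y$ and $X\setminus Y$ lies inside one of these sets, delete an end of smaller weight. The resulting sets are good and disjoint. An active arc with ends $u,v$ causes a deletion with probability at most $1/K$, and
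\[
 \min\{\psi_u^2,\psi_v^2\}\le\psi_u\psi_v\le2\lambda B_{uv}\psi_u\psi_v.
\]
Taking expectations and using the maximality of $w(Z)$ proves \eqref{eq:setbound}.

Now let $x$ be any real vector on $X$, and put $\varphi_v:=x_v/\psi_v$. With sums over unordered pairs, the inequality $B\psi\le\theta\psi$ gives
\begin{align*}
 \sum_{\{u,v\}}B_{uv}\psi_u\psi_v(\varphi_u-\varphi_v)^2&\le\theta\|x\|^2-\ip x{Bx},\\
 \sum_{\{u,v\}}B_{uv}\psi_u\psi_v(\varphi_u+\varphi_v)^2&\le2\theta\|x\|^2.
\end{align*}
Apply \eqref{eq:setbound} to $Y=\{v:\varphi_v^2>t\}$ and integrate over $t>0$. The last sum in \eqref{eq:setbound} becomes $\sum_{\{u,v\}}B_{uv}\psi_u\psi_v|\varphi_u^2-\varphi_v^2|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:vecbound}
 \sum_{v\in Z}x_v^2\ge\frac34\|x\|^2-\frac{2\lambda}K\sqrt{2\theta}\,\|x\|\sqrt{\theta\|x\|^2-\ip x{Bx}}.
\end{equation}

Suppose that $\|W_{U\setminus Z}\|>(1-\eta/10)\lambda$. Then there is a unit vector $g$ on $U$ which vanishes on $Z$ and has $\ip g{Ag}\ge1-\eta/10$. Put $x:=QAg$. Since $g$ vanishes on $Z$,
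\begin{equation}\label{eq:small}
 \sum_{v\in Z}x_v^2\le\|Ag-g\|^2\le2-2\ip g{Ag}\le\eta/5.
\end{equation}
On the other hand, \eqref{eq:sample} gives $\bigl|\|x\|^2-\eta\|Ag\|^2\bigr|\le\eta^4$, and so
\[
 (1-o(1))\eta\le\|x\|^2\le\eta+\eta^4.
\]
As $1-t^3\le3(1-t)$ on $[-1,1]$, we have $\ip g{A^3g}\ge1-0.3\eta$. Two further applications of \eqref{eq:sample} yield
\begin{align*}
 \ip x{Bx}=\ip x{AQAg}&\ge\eta\ip x{A^2g}-\eta^4=\eta\ip g{(AQA)Ag}-\eta^4\\
 &\ge\eta^2\ip g{A^3g}-2\eta^4\ge\eta^2-0.3\eta^3-2\eta^4.
\end{align*}
Hence $\theta\|x\|^2-\ip x{Bx}\le\eta^3$. Also $\lambda/K\le(\log d)/\eta$ and $\sqrt{2\theta}\,\|x\|\le2\eta$. The right side of \eqref{eq:vecbound} is therefore at least
\[
 \Bigl(\frac34-o(1)\Bigr)\eta-4\eta^{3/2}\log d>\frac\eta5,
\]
contrary to \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichromatic}]
Make the reductions at the start of this section, which cost a factor of $24$. Apply Lemma~\ref{lem:round} to the set of uncolored vertices with $\lambda_i=3d(1-\eta/10)^i$ for $i=0,1,\dots$, until $\lambda_i<d/\log d$. Since $\eta\sum_i\lambda_i\le30d$, this uses $O(d\log\log d/\log d)$ good sets.

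By \eqref{eq:cost}, every set $S$ of remaining vertices contains at most $|S|d/\log d$ active arcs. The graph formed by these arcs therefore has a proper coloring with at most $2d/\log d+1$ colors. Its color classes are good, which completes the proof.
\end{proof}

\section{Equitable colorings}\label{sec:equitable}

Let $c>0$ be a sufficiently small constant. By Theorem~\ref{thm:cdkwy}, after decreasing $c$ it is enough to prove Theorem~\ref{thm:main} for large $k$. Put $d:=\floor{ck\log k/\log\log k}$. Then
\begin{equation}\label{eq:params}
 k\le d\le k\log d,\qquad \frac{d\log\log d}{\log d}\le2ck,\qquad \frac d{\log d}=o(k).
\end{equation}
Let $D$ be an oriented graph on $n$ vertices with $\Dmin(D)\le d$.

By \cite[Observation~3.2(i)]{CDKWY}, every oriented graph of sufficiently large order $n$ has an equitable acyclic $k$-coloring whenever $k\ge2n/\log_2n$. This settles the case $k<n\le10^5d$, and the case $n\le k$ is trivial. So assume that $n>10^5d$, and set
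\[
 r:=\floor{n/k},\qquad t:=\ceil{(\log d)^3}.
\]

Let $V^+$ be the set of vertices of outdegree at most $d$, and let $V^-:=V(D)\setminus V^+$. Write $N^*(v):=N^+(v)$ for $v\in V^+$ and $N^*(v):=N^-(v)$ for $v\in V^-$. Thus $|N^*(v)|\le d$ for all $v$. Put $N^*(S):=\bigcup_{v\in S}N^*(v)$. Call a set \emph{pure} if it lies in $V^+$ or in $V^-$. We will use the following fact.
\begin{quote}
$(*)$\quad If $S$ is pure and acyclic, and $I$ is an acyclic set disjoint from $S\cup N^*(S)$, then $S\cup I$ is acyclic.
\end{quote}
Indeed, all arcs between $S$ and $I$ have the same direction.

\subsection{Almost perfect tilings}

\begin{lemma}\label{lem:two}
Let $d'$ be sufficiently large and let $q:=\log(4d')/(80000d')$. Let $S,B$ be disjoint nonempty pure sets with $|B|\ge800d'$. Suppose that $|N^*(v)\cap S|\le d'$ and $|N^*(v)\cap B|\le d'$ for all $v\in S\cup B$. Then some acyclic set has at least $q|B|$ vertices in $B$ and at least $\frac q2\min\{|S|,|B|\}$ vertices in $S$.
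\end{lemma}

\begin{proof}
By passing to a subset, assume that $|S|\le|B|$. Let $V_1:=B$, with the arcs of $D[B]$ and at level $0$. Form $V_2$ from $\ceil{|B|/|S|}$ disjoint copies of $D[S]$, deleting vertices so that $|V_2|=|B|$. If $S\subseteq V^+$, place $V_2$ at level $1$ and give every copy the arcs of $D$ from $S$ to $B$. If $S\subseteq V^-$, place $V_2$ at level $-1$ and give every copy the arcs from $B$ to $S$.

This oriented graph has cost at most $4d'|B|$. By Proposition~\ref{prop:sets}, it has a good set with at least $q|B|$ vertices in each part. One of the copies of $S$ contains at least $q|S|/2$ of these vertices. Together with the selected vertices of $B$, they form an acyclic set of $D$ by $(*)$.
\end{proof}

\begin{lemma}\label{lem:tiling}
Let $U\subseteq V(D)$ with $|U|\ge n/2$. Given a list of positive integers, each at most $4r$ and with sum at most $|U|-5n/t$, there are disjoint acyclic subsets of $U$ having these sizes.
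\end{lemma}

\begin{proof}
By symmetry, assume that $|U\cap V^+|\ge n/4$. Assign the vertices of $U$ independently and uniformly to sets $R_1,\dots,R_t$. Put $d':=2d/t$, and call $v\in U$ \emph{exceptional} if $|N^*(v)\cap R_i|>d'$ for some $i$. By Chernoff's bound, this has probability at most $te^{-d/(3t)}$. By Chernoff's and Markov's inequalities, we can fix the partition so that
\begin{itemize}[itemsep=0pt]
\item at most $n/t^2$ vertices are exceptional;
\item $|R_t|\le2n/t$;
\item each $R_i\cap V^+$ contains a set $B_i$ of at least $n/(5t)$ nonexceptional vertices.
\end{itemize}
Let $q$ be as in Lemma~\ref{lem:two}, so that $q\ge10^{-6}t\log d/d$.

We construct the acyclic sets one at a time, stopping as soon as the list is exhausted. For $i=1,\dots,t-1$, and for each of the two signs in turn, let $S$ denote the set of currently unused nonexceptional vertices of $R_i\cap V^\pm$. Let $B$ denote the currently unused part of $B_{i+1}$. We will maintain $|B|\ge n/(10t)$. This implies $|B|\ge800d'$ and, by \eqref{eq:params}, $q|B|/2\ge4r$.

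While $|S|>n/t^2$, apply Lemma~\ref{lem:two}. From the resulting acyclic set, choose a subset of the next required size, using as many vertices of $S$ as possible. If this step uses a vertex of $B$, then $|S|<|B|$ and the step removes at least $q|S|/2$ vertices from $S$. For each $i$, the number of such steps is therefore
\[
 O\Bigl(\frac{\log t}q+1\Bigr)=O\Bigl(\frac{d\log\log d}{t\log d}\Bigr)=O(ck/t),
\]
with absolute implied constants. They use $O(cn/t)$ vertices of $B_{i+1}$. This is at most $n/(10t)$ when $c$ is small, so the lower bound on $|B|$ is maintained.

If the procedure runs to the end, then at most $n/t^2+2t\cdot n/t^2+2n/t\le5n/t$ vertices of $U$ are unused. Hence the list is exhausted.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

List the $k$ class sizes of an equitable partition of $V(D)$. Each is $r$ or $r+1$. Put $m:=\floor{k/100}$. Group $2m$ of these sizes into $m$ pairs, and group the others into triples and at most two singletons. There are at least $k/4$ triples.

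Let $s:=\ceil{5n/t}$, and write $s=s_1+\dots+s_m$ with integers $s_i$ differing by at most one. Then $s_i\le1+600n/(tk)$. From \eqref{eq:params} and $n>10^5d$ we obtain
\begin{equation}\label{eq:si}
 ds_i\le2\cdot10^{-5}n\qquad\text{and}\qquad s_i\le r/10.
\end{equation}

Let $U_0$ be the set of vertices that belong to $N^*(v)$ for at most $2d$ vertices $v$. Then $|U_0|\ge n/2$. By Lemma~\ref{lem:tiling}, there are disjoint acyclic sets $C_1,\dots,C_m\subseteq U_0$ such that $|C_i|+s_i$ is the sum of the $i$th pair. Apply the lemma again, to $V(D)\setminus\bigcup_iC_i$, to obtain an acyclic set for each triple and each singleton, whose size is the sum of that group. Exactly $s$ vertices remain. Let $S$ be the set of these vertices.

By Theorem~\ref{thm:dichromatic} and \eqref{eq:params}, if $c$ is small then $S$ can be partitioned into $m$ pure acyclic sets, some possibly empty. We next partition $S$ into sets $P_1,\dots,P_m$ with $|P_i|=s_i$, each a union of two disjoint pure acyclic sets. This is the argument behind Walker's alias method~\cite{Walker}. Among the $m$ acyclic sets, a smallest has size at most $s/m$. If $m\ge2$, another has size at least $\ceil{s/m}$, which is one of the numbers $s_i$. Form $P_i$ from all of the first set and the required number of vertices of the second, and continue by induction on $m$.

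For $i=1,\dots,m$ in turn, choose a set $T_i$ belonging to a triple, different from those already chosen, such that
\begin{equation}\label{eq:relay}
 |N^*(P_i)\cap T_i|\le\frac r{10}\qquad\text{and}\qquad\sum_{v\in T_i}|N^*(v)\cap C_i|\le\frac{600dr}k.
\end{equation}
This is possible. By \eqref{eq:si}, the first condition excludes at most $10ds_i/r\le k/100$ sets. Since $C_i\subseteq U_0$ and $|C_i|\le3r$, we have $\sum_{v\in V(D)}|N^*(v)\cap C_i|\le6dr$, so the second condition also excludes at most $k/100$ sets. Fewer than $k/100$ sets have been chosen before.

The set $T_i$ has a pure subset of size at least $3r/2$. Let $Q_i$ consist of the $s_i$ vertices $v$ of this subset for which $|N^*(v)\cap C_i|$ is smallest. By \eqref{eq:relay} and \eqref{eq:si},
\[
 |N^*(Q_i)\cap C_i|\le\frac{400ds_i}k\le\frac r{10}.
\]

We now move $Q_i$ from $T_i$ to $C_i$, and put $P_i$ in its place. The set $C_i\cup Q_i$ has the size of the $i$th pair, and $|C_i\setminus N^*(Q_i)|\ge2r-r/5\ge r+1$. By $(*)$, we can extend $Q_i$ inside $C_i\cup Q_i$ to an acyclic set of the first size in this pair. The rest of $C_i$ is an acyclic set of the second size.

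Similarly, $(T_i\setminus Q_i)\cup P_i$ has the size of its triple, and
\[
 |T_i\setminus(Q_i\cup N^*(P_i))|\ge3r-r/5\ge2r+2.
\]
By $(*)$, the two pure acyclic parts of $P_i$ extend inside $(T_i\setminus Q_i)\cup P_i$ to disjoint acyclic sets of the first two sizes in the triple. The rest of $T_i\setminus Q_i$ is an acyclic set of the third size.

Finally, split each unchanged acyclic set into classes of the sizes in its group. This gives an equitable acyclic $k$-coloring of $D$.\qed

\section{Concluding Remarks}

Together with the upper bound in~\cite{CDKWY}, Theorem~\ref{thm:main} gives
\[
 c\,\frac{k\log k}{\log\log k}-1\le f(k)\le(1+o(1))k\log_2k.
\]
Proposition~\ref{prop:sets} has no $\log\log$ loss. The loss enters in two places: in Lemma~\ref{lem:weighted}, where we keep only one residue class of weight scales, and in Lemma~\ref{lem:tiling}, where the uncovered set is shrunk by a factor $t^2$. We expect that neither loss is necessary.

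\begin{conjecture}
$f(k)=\Theta(k\log k)$.
\end{conjecture}

The coloring in Theorem~\ref{thm:cdkwy} can be found in polynomial time~\cite{CDKWY}. Our proof of Theorem~\ref{thm:main} maximizes partition functions and chooses optimal partial colorings, and it gives no such algorithm.

\begin{question}
Can the coloring in Theorem~\ref{thm:main} be found in polynomial time?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABK} R.~Aharoni, E.~Berger and O.~Kfir, Acyclic systems of representatives and acyclic colorings of digraphs, \emph{J. Graph Theory} 59 (2008), 177--189.

\bibitem{AW} C.~Akemann and N.~Weaver, A Lyapunov-type theorem from Kadison--Singer, \emph{Bull. Lond. Math. Soc.} 46 (2014), 517--524.

\bibitem{CDKWY} Y.~Chang, L.~DeBiasio, H.~A.~Kierstead, S.~Wei and J.~Yan, The Hajnal--Szemer\'edi theorem in digraphs revisited, arXiv:2608.12207.

\bibitem{CS} I.~Choi and K.~Sieniawski, A proof of the Chen--Lih--Wu conjecture on equitable coloring, arXiv:2612.18726.

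\bibitem{CDKM} A.~Czygrinow, L.~DeBiasio, H.~A.~Kierstead and T.~Molla, An extension of the Hajnal--Szemer\'edi theorem to directed graphs, \emph{Combin. Probab. Comput.} 24 (2015), 754--773.

\bibitem{Erdos} P.~Erd\H{o}s, Problems and results in number theory and graph theory, in \emph{Proceedings of the Ninth Manitoba Conference on Numerical Mathematics and Computing} (1979), 3--21.

\bibitem{EM} P.~Erd\H{o}s and L.~Moser, On the representation of directed graphs as unions of orderings, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 9 (1964), 125--132.

\bibitem{Golowich} N.~Golowich, The $m$-degenerate chromatic number of a digraph, \emph{Discrete Math.} 339 (2016), 1734--1743.

\bibitem{HS} A.~Hajnal and E.~Szemer\'edi, Proof of a conjecture of P.~Erd\H{o}s, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970, 601--623.

\bibitem{HKPP} A.~Harutyunyan, K.~Kawarabayashi, L.~Picasarri-Arrieta and G.~Puig i Surroca, $(\Delta-1)$-dicolouring of digraphs, preprint, 2025.

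\bibitem{HM} A.~Harutyunyan and B.~Mohar, Strengthened Brooks' theorem for digraphs of girth at least three, \emph{Electron. J. Combin.} 18 (2011), P195.

\bibitem{Johansson} A.~Johansson, Asymptotic choice number for triangle free graphs, DIMACS technical report, 1996.

\bibitem{KPA} K.~Kawarabayashi and L.~Picasarri-Arrieta, An analogue of Reed's conjecture for digraphs, in \emph{Proceedings of SODA 2025}.

\bibitem{MSS} A.~W.~Marcus, D.~A.~Spielman and N.~Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015), 327--350.

\bibitem{MS} T.~S.~Motzkin and E.~G.~Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, \emph{Canad. J. Math.} 17 (1965), 533--540.

\bibitem{OpenAI} OpenAI, Correspondence coloring graphs with a forbidden clique, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PA} L.~Picasarri-Arrieta, Strengthening the directed Brooks' theorem for oriented graphs and consequences on digraph redicolouring, \emph{J. Graph Theory} 106 (2024), 5--22.

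\bibitem{Treglown} A.~Treglown, On directed versions of the Hajnal--Szemer\'edi theorem, \emph{Combin. Probab. Comput.} 24 (2015), 873--928.

\bibitem{Walker} A.~J.~Walker, An efficient method for generating discrete random variables with general distributions, \emph{ACM Trans. Math. Software} 3 (1977), 253--256.

\end{thebibliography}

\end{document}
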